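# A short proof of delocalization for two-dimensional random band matrices with logarithmic bandwidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lai and Yang proved that the bulk eigenvectors of the two-dimensional Gaussian block band matrix are delocalized when $W\ge(\log N)^{1+\varepsilon}$. We give a short, self-contained proof, based on one differential inequality for the expectation of one explicit function of the resolvent. The proof needs only $W\ge C\log N$, and it bounds the squared eigenvector entries by $C\log N/N$. It works without change in every dimension.

## 1. Introduction

### The model and previous results

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$. Write $a\approx b$ if $a,b\in\Lambda$ are equal or adjacent, and set
$$s=\frac1{2d+1},\qquad S_{ab}=s\,\mathbf 1_{a\approx b},\qquad \Delta=I-S .$$
Split $\mathbb C^N=\bigoplus_{a\in\Lambda}\mathbb C^n$ into blocks, so that $N=nL^d$. Let $H$ be a Hermitian matrix with centred Gaussian entries, independent up to symmetry, real on the diagonal and circularly symmetric off it. Their variances are
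$$\mathbb E|H_{ij}|^2=S_{ab}/n\qquad\text{for } i \text{ in block } a \text{ and } j \text{ in block } b .$$
For $n=W^d$ this is the block band matrix of bandwidth $W$. For $d=2$ it is the model of [4, 8].

Bulk delocalization was proved for $W\ge N^{1/2+\varepsilon}$ in $d=1$ by Yau and Yin [13], and for more general ensembles by Erdős and Riabov [6]. Ghosal and Remy [7] obtained mean-square quantum unique ergodicity in $d=1$ whenever $W^2/N\to\infty$. Delocalization for $W\ge N^\varepsilon$ was proved in [4] for $d=2$ and in [5] for $d\ge3$. The best result in $d=2$ is the following.

**Theorem (Lai–Yang [8, Theorem 1.1]).** *Let $d=2$ and $\mathfrak L=10+\log N$. Fix $\kappa\in(0,2)$, $A>1$, $A'>A+100$ and $D>0$. Suppose that $\mathfrak L^A\le W\le\mathfrak L^{A'}$ and $N$ is large. Then, with probability at least $1-N^{-D}$, every unit eigenvector $\psi$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies $\max_i|\psi(i)|^2\le(\log W)^{10}\mathfrak L^2/N$.*

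To my knowledge, the only proof is the one in Sections 2–7 of [8]. It is a stochastic bootstrap for five coupled families of observables. It uses pointwise propagator estimates, a two-sided regularization, and spatial moments whose order diverges as $A\downarrow1$.

### Results

Put $\mathcal R_1=L$, $\mathcal R_2=\log L$, and $\mathcal R_d=1$ for $d\ge3$.

**Theorem 1.** *Fix $d\ge1$, $\kappa\in(0,2)$ and $D>0$. There is $C_0=C_0(d,\kappa,D)$ such that the following holds whenever $n\ge C_0\mathcal R_d\log N$. With probability at least $1-N^{-D}$, every unit eigenvector $\psi$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies*
$$\max_i|\psi(i)|^2\le C_0\frac{\log N}{N}.$$

For $d=2$ the hypothesis holds once $W\ge\sqrt{C_0}\log N$. So Theorem 1 contains the Lai–Yang theorem, with a weaker hypothesis and a stronger conclusion. For $d=1$ the hypothesis reads $W^2\ge C_0N\log N$, and for $d\ge3$ it reads $W^d\ge C_0\log N$.

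Theorem 1 follows from a local law. Let $m(z)$ be the root of $m^2+zm+1=0$ with $\operatorname{Im}m>0$. Define
$$\vartheta(\eta)=\big((\Delta+\eta)^{-1}\big)_{aa},$$
which does not depend on $a$.

**Theorem 2.** *There is $C=C(d,\kappa)$ with the following property. For all $n$ and $L$, every unit vector $x_*$, every $\varepsilon\in(0,1]$, and every $z=E+i\eta_*$ with $|E|\le2-\kappa$ and $0<\eta_*\le1$,*
$$\mathbb P\big(|\langle x_*,(H-z)^{-1}x_*\rangle-m(z)|\ge\varepsilon\big)\le N^C\exp\Big(-\frac{\varepsilon^2n}{C\vartheta(\eta_*)}\Big).$$

*Proof of Theorem 1.* Take $\eta_*=C_0\log N/(4N)$. We may assume $\eta_*\le1$, since otherwise the claim is trivial. The eigenvalue of $\Delta$ at frequency $k\in\mathbb Z^d\cap(-L/2,L/2]^d$ is at least $|k|^2/(CL^2)$. Hence
$$\vartheta(\eta_*)\le\frac{n}{N\eta_*}+C\mathcal R_d\le\frac{Cn}{C_0\log N}.$$
Apply Theorem 2 with $\varepsilon=1$ to each coordinate vector and to each $E$ in an $\eta_*$-net of $[-2+\kappa,2-\kappa]$ with at most $CN$ points. If $C_0$ is large, then with probability at least $1-N^{-D}$ we have $\operatorname{Im}(H-E-i\eta_*)^{-1}_{jj}\le2$ for all these $j$ and $E$. If the eigenvalue of $\psi$ is within $\eta_*$ of $E$, the spectral theorem gives
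$$|\psi(j)|^2\le2\eta_*\operatorname{Im}(H-E-i\eta_*)^{-1}_{jj}\le4\eta_*.\qquad\square$$

The other results of [8] (the averaged law, spatial profiles, quantum diffusion, and the failure of the local law for smaller $W$) are not needed here and are not reproved. The conjectured two-dimensional threshold $W\asymp\sqrt{\log N}$ is not reached.

### Method and credit

We switch on the diagonal blocks of $H$ gradually while lowering the spectral parameter. The resolvent $G$ defines an electrical network on $\Lambda$, with conductances proportional to $\|G_{ab}\|_{\rm HS}^2$. Three observations shorten the proof.

1. Only a lower bound on the Dirichlet form of this network is needed. It is propagated by a Riccati inequality (Section 5).
2. That lower bound gives a Nash-type inequality, which controls the $\ell^4$ norm of $Gx$. This replaces all estimates of spatial decay (Section 4).
3. The remaining error is linear in the block traces of $G-m$. We integrate it by parts against the whole Lyapunov function, so no sharp estimate of these traces is needed (Section 6).

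The characteristic method is taken from [11, 13]. A flow in the diagonal blocks alone is used for the block Anderson model in [9]. Three ideas come from [8]: closing the estimates with operator norms of blocks, conjugating the two-loop matrix by a deterministic form and bounding its noise through commutators, and integrating by parts under a smooth cutoff. Identity (2.4) underlies the light-weight expansion of [12]. The use of $\ell^p\to\ell^q$ resolvent bounds was suggested by [2], and the passage from moments to operator norms follows [1]. The network is modelled on the multi-probe conductance of [3].

No result of these papers is used. Besides Gaussian integration by parts, the Schur test and Riesz–Thorin interpolation, we use two textbook facts [10].

**(G1)** A $1$-Lipschitz function $\varphi$ of a standard Gaussian vector satisfies $\|\varphi-\mathbb E\varphi\|_{L^q}\le C\sqrt q$ for $q\ge1$.

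**(G2)** An $n\times n$ matrix $Y$ with independent centred complex Gaussian entries of variance $1/n$ satisfies $\|Y\|\le C$ and $\|Y\|_{\rm HS}^2\ge n/2$ with probability at least $1-Ce^{-n/C}$.

## 2. Interpolation

Fix $z$, $x_*$ and $\varepsilon$ as in Theorem 2. Constants $C$ depend only on $d$ and $\kappa$. Write $m=m(z)$ and $v=\operatorname{Im}m$, so that $|m|\le1$ and $v\ge1/C$.

We write $|\cdot|$ for Euclidean norms, and $\|\cdot\|$, $\|\cdot\|_{\rm HS}$, $\|\cdot\|_{\rm tr}$ for the operator, Hilbert–Schmidt and trace norms. Let $P_a$ be the projection onto block $a$. We put $u_a=P_au$, $G_{ab}=P_aGP_b$ and $\|u\|_q=(\sum_a|u_a|^q)^{1/q}$. For a function $f$ on $\Lambda$, let $\hat f=\sum_af_aP_a$. Quadratic forms on $\mathbb R^\Lambda$ are identified with symmetric matrices.

Let $H_0$ be $H$ with its diagonal blocks set to zero. Let $\xi$ be an independent block-diagonal matrix whose blocks are independent GUE matrices with entry variance $1/n$. For $0\le t\le s$ set
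$$H_t=H_0+\sqrt t\,\xi,\qquad z_t=z+(s-t)m,\qquad G=(H_t-z_t)^{-1},\qquad\eta=\operatorname{Im}z_t .$$
Then $H_s$ has the law of $H$, and $H_t$ has variance profile $S_t=S-(s-t)I$. Also $\dot\eta=-v$ and $\eta_*\le\eta\le2$. Define
$$g_a=n^{-1}\operatorname{Tr}G_{aa},\qquad v_a=\operatorname{Im}g_a,\qquad\mathcal L_{ab}=n^{-1}\|G_{ab}\|_{\rm HS}^2 .$$
Ward's identity reads
$$GG^*=G^*G=\frac{\operatorname{Im}G}{\eta},\qquad\text{so that}\qquad\sum_b\mathcal L_{ab}=\sum_b\mathcal L_{ba}=\frac{v_a}\eta.\tag{2.1}$$

From now on $\mathbb E_\xi$ averages over a fresh copy of $\xi$, with $G$ fixed. For fixed matrices $V$ and $V'$,
$$\mathbb E_\xi|\operatorname{Tr}\xi V|^2=\frac1n\sum_c\|V_{cc}\|_{\rm HS}^2,\qquad
\mathbb E_\xi\|V\xi V'\|_{\rm HS}^2=\frac1n\sum_c\|VP_c\|_{\rm HS}^2\|P_cV'\|_{\rm HS}^2.\tag{2.2}$$

### Two Gaussian identities

Our observables are smooth functions $\Phi(t,G)$, with $G$ regarded as a general complex matrix. Let $\Phi'[V]$ and $\Phi''[V,V']$ be the real derivatives in $G$, and let $\Phi''[V]=\Phi''[V,V]$. Put
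$$\partial_A\Phi=\Phi'[GAG],\qquad\mathcal D\Phi=\partial_t\Phi+\tfrac12\mathbb E_\xi\Phi''[G\xi G].$$
Directions and test vectors are held fixed during differentiation, even when they are afterwards chosen to depend on $G$.

The first two derivatives of the resolvent along $\xi$ are $-G\xi G$ and $2G\xi G\xi G$. Also $\mathbb E_\xi\,\xi G\xi=\hat g$ and $\dot z_t=-m$. So the heat equation gives
$$\frac d{dt}\mathbb E\Phi=\mathbb E\big[\mathcal D\Phi+\partial_{\hat g-m}\Phi\big].\tag{2.3}$$

For the second identity, define
$$\zeta_b=1+z_tg_b+g_b(S_tg)_b,\qquad Y_b=n^{-2}\sum_a(S_t)_{ab}G_{ab}=Y_b^1+iY_b^2,$$
where $Y_b^1$ and $Y_b^2$ are Hermitian. Then
$$\mathbb E[\zeta_b\Phi]=-\mathbb E\big[\partial_{Y_b^1}\Phi+i\,\partial_{Y_b^2}\Phi\big].\tag{2.4}$$
To see this, write $1+z_tg_b=n^{-1}\sum_{i\in b}\sum_j(H_t)_{ij}G_{ji}$ and integrate by parts in $(H_t)_{ij}$. The derivative of $G_{ji}$ in the entry $(j,i)$ is $-G_{jj}G_{ii}$, which produces $-g_b(S_tg)_b\Phi$. The derivatives of $\Phi$ produce the right side of (2.4).

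### Local families and a short-range kernel

We call $(A_b)_{b\in\Lambda}$ a *local family* if $\|A_b\|\le1$ and $(A_b)_{cc'}=0$ unless $c\approx b$ and $c'\approx b$.

Let $\beta=(1-s+sv^2/2)^{-1}\ge1$. Since $S_0$ has row sums $1-s$, the series
$$J=(I-\beta S_0)^{-1}=\sum_{k\ge0}(\beta S_0)^k$$
defines a symmetric matrix with nonnegative entries and constant row sum $\sigma\le C$. It satisfies
$$J_{aa}\ge1,\qquad J_{a'b}\le CJ_{ab}\ \text{ if }a'\approx a,\qquad\sum_{a,b}J_{ab}(f_a-f_b)^2\le C\langle f,\Delta f\rangle.\tag{2.5}$$
The first two bounds follow from $J=I+\beta S_0J$, and the third from $\sigma-J=\sigma\beta\Delta J$. In particular $J_{ab}\ge1/C$ when $a$ and $b$ are within distance two.

### The initial time

**Lemma 3.** *At $t=0$ the following hold.*

*(a) For $|x|\le1$ and $q\ge1$, we have $\|\langle x,(G-m)x\rangle\|_{L^q(\mathbb P)}\le C\sqrt{q/n}$.*

*(b) There is a constant $\gamma=\gamma(d,\kappa)\in(0,v/100]$ such that, with probability at least $1-CNe^{-n/C}$,*
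$$\frac{\eta^2}{2n}\|[\hat f,G]\|_{\rm HS}^2\ge\gamma\langle f,\Delta f\rangle\qquad\text{for all }f\in\mathbb R^\Lambda .$$

*Proof.* (a) At $t=0$ we have $\eta\ge sv\ge1/C$. So $\langle x,Gx\rangle$ and $g_a$ are $C$-Lipschitz functions of $H_0$ in the Hilbert–Schmidt norm. By (G1), their fluctuations in $L^q$ are at most $C\sqrt{q/n}$.

The law of $H_0$ is invariant under translations and under conjugation by block-diagonal unitaries. Hence $\mathbb EG=\mu I$ for a scalar $\mu$ with $\operatorname{Im}\mu>0$. Identity (2.4) with $\Phi=1$ gives
$$1+z_0\mu+(1-s)\mu^2=O(1/n).$$
The left side vanishes when $\mu$ is replaced by $m$. Subtracting gives $(\mu-m)\big(z_0+(1-s)(\mu+m)\big)=O(1/n)$. The second factor has imaginary part at least $1/C$, so $\mu=m+O(1/n)$.

(b) By (G2), with the stated probability we have $\|H_0\|\le C$ and $\|(H_0)_{ab}\|_{\rm HS}^2\ge sn/2$ for all adjacent $a,b$. Then $\|[\hat f,H_0]\|_{\rm HS}^2\ge n\langle f,\Delta f\rangle$. Now use $[\hat f,H_0]=-(H_0-z_0)[\hat f,G](H_0-z_0)$. $\square$

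## 3. The Lyapunov function

Let $\delta\le v/200$ be a small positive constant depending only on $d$ and $\kappa$. The constants $C$ below do not depend on $\delta$. Replacing $\varepsilon$ by $\delta\varepsilon$, it suffices to prove Theorem 2 for $\varepsilon\le\delta$. Write $\vartheta_*=\vartheta(\eta_*)$ and set
$$p=\Big\lfloor\frac{\delta^2\varepsilon^2n}{\vartheta_*}\Big\rfloor,\qquad\theta=\frac p{\delta\varepsilon^2n},\qquad B=\frac{13\varepsilon n}p .$$
We may assume $p\ge1$, since otherwise Theorem 2 is trivial with constant $\delta^{-2}$. From $\vartheta_*\ge\max\{1/3,\,n/(N\eta_*)\}$ we obtain
$$\eta_*\ge\frac1N,\qquad\frac pn\le3\delta^2\varepsilon^2,\qquad\theta\vartheta_*\le\delta,\qquad B\ge\max\{13,\vartheta_*\},\qquad\theta B\le\frac{13}{\varepsilon^2}.\tag{3.1}$$

**The vector part.** For $|x|\le1$ define
$$w_x=\langle x,(G-m)x\rangle,\qquad Z_x=\|Gx\|_4^4+\|G^*x\|_4^4,\qquad R_x=\frac12+\frac{|w_x|^2}{\varepsilon^2}+\theta\eta Z_x .$$
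Let $\nu_{ab}$ be the law of $(x+y)/2$, where $y$ and $x$ are independent uniform unit vectors in blocks $a$ and $b$. Let $\nu$ be the sum of all the $\nu_{ab}$ and of a unit mass at $x_*$. Put
$$U_1=\int R_x^p\,d\nu(x).$$

**The network part.** Define the Dirichlet form
$$\mathcal C(f)=\frac{\eta^2}2\sum_{a,b}\mathcal L_{ab}(f_a-f_b)^2=\frac{\eta^2}{2n}\|[\hat f,G]\|_{\rm HS}^2,\qquad f\in\mathbb R^\Lambda .$$
We compare it with the inverse of the deterministic matrix
$$K=T+rI,\qquad\text{where}\quad T=\gamma^{-1}(\Delta+\eta_*)^{-1}\quad\text{and}\quad r=\frac{1.1}{v\eta}.$$
Put
$$X=K^{1/2}(\mathcal C+\gamma\eta_*)K^{1/2},\qquad\Omega=e^{p(0.9-X)},\qquad U_2=\operatorname{Tr}\Omega .$$

**The full function.** Let
$$U=U_1+U_2+|\Lambda|e^{-p/10}.$$
Fix a smooth, concave, nondecreasing function $\chi$ on $[0,\infty)$ that is the identity on $[0,1/4]$ and constant on $[1/2,\infty)$. Then $\frac14\min(U,1)\le\chi(U)\le\min(U,1)$.

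**Proposition 4.** *If $\delta$ is small enough, then for $0<t<s$,*
$$\frac d{dt}\mathbb E\chi(U)\le C\Big(\frac1\eta+p\theta|\vartheta'(\eta)|\Big)\,\mathbb E\chi(U).$$

*Proof of Theorem 2.* At $t=0$ we have $Z_x\le C$ and $\theta\le3\delta$. So Lemma 3(a) and (3.1) give $\|R_x\|_{L^p(\mathbb P)}\le\frac12+C\delta\le\frac34$. On the event of Lemma 3(b), we have $\mathcal C+\gamma\eta_*\succeq T^{-1}\succeq K^{-1}$, and hence $X\succeq I$. Therefore, at $t=0$,
$$\mathbb E\chi(U)\le CNe^{-n/C}+(|\Lambda|^2+1)(3/4)^p+2|\Lambda|e^{-p/10}\le CN^2e^{-p/10}.$$
By (3.1), $\int_0^s\eta^{-1}dt\le C\log N$ and $\int_0^s\theta|\vartheta'(\eta)|\,dt\le C\delta$. Grönwall's inequality now gives, at $t=s$,
$$\mathbb E\chi(U)\le N^Ce^{-p/10+C\delta p}\le N^Ce^{-p/20}.$$
If $|w_{x_*}|\ge\varepsilon$, then $U\ge1$ and $\chi(U)\ge1/4$. Since $p\ge\delta^2\varepsilon^2n/(2\vartheta_*)$, the theorem follows. $\square$

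It remains to prove Proposition 4. The derivatives of $\chi(U)$ vanish unless $U<1$. **All the remaining lemmas are deterministic and assume $U<1$.**

**Lemma 5.** *We have $X\succeq0.9$ and $|g_a-m|\le2\varepsilon$. In particular $|v_a-v|\le v/100$. Moreover,*
$$\|G_{ab}\|\le B,\qquad\mathcal L_{ab}\le B,\qquad\|GP_a\|^2\le\frac B\eta,\qquad\|GP_a\|_{\rm HS}^2\le\frac{2n}\eta,\qquad\|Gy\|_4\le\sqrt{\frac B\eta}\,\|y\|_{4/3},\tag{3.2}$$
*and the same bounds hold for $G^*$. Finally, for all $f\in\mathbb R^\Lambda$,*
$$\eta\langle f,\mathcal Lf\rangle\le\frac v4\|f\|_2^2+C\eta^2|\vartheta'(\eta)|\,\|f\|_1^2.\tag{3.3}$$

*Proof.* The bound $U_2<1$ gives $X\succeq0.9$. The bound $U_1<1$ gives $\|w\|_{L^{2p}(\nu_{ab})}\le\varepsilon$. Since $\int w\,d\nu_{aa}=(g_a-m)/2$, we get $|g_a-m|\le2\varepsilon$.

Let $A=(G-m)_{ab}$, and let $x,y$ be as in the definition of $\nu_{ab}$. By polarization,
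$$\langle y,Ax\rangle=4\int_0^{2\pi}e^{i\phi}\,w_{(x+e^{i\phi}y)/2}\,\frac{d\phi}{2\pi},$$
so $\langle y,Ax\rangle$ has $L^{2p}$ norm at most $4\varepsilon$. For a fixed unit vector $e$ in block $a$, the variable $|\langle y,e\rangle|^2$ has the $\mathrm{Beta}(1,n-1)$ law. As $p\le n/10$,
$$\mathbb E_y|\langle y,e\rangle|^{2p}=\binom{n+p-1}p^{-1}\ge\Big(\frac p{3n}\Big)^p.$$
It follows that $|Ax|$ has $L^{2p}$ norm at most $4\varepsilon\sqrt{3n/p}$. In particular,
$$n^{-1}\|A\|_{\rm HS}^2=\mathbb E_x|Ax|^2\le48\varepsilon^2n/p.$$
Also $|Ax|\ge\|A\||\langle e',x\rangle|$ for a top singular vector $e'$, so the same moment formula gives $\|A\|\le12\varepsilon n/p$. Since $|m|\le1\le\varepsilon n/p$, the first two bounds in (3.2) follow. The next two follow from (2.1).

For any unit vectors $e_a,e'_a$ in the blocks, the scalar matrix $\langle e_a,G_{ab}e'_b\rangle$ has $\ell^1\to\ell^\infty$ norm at most $B$ and $\ell^2\to\ell^2$ norm at most $1/\eta$. Riesz–Thorin gives the last bound in (3.2).

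For (3.3), write $K^{-1}=r^{-1}(I-\Pi)$ with $\Pi=(I+rT^{-1})^{-1}$. The bound on $X$ says that $\mathcal C\succeq0.9K^{-1}-\gamma\eta_*$. By (2.1),
$$\eta\langle f,\mathcal Lf\rangle=\sum_av_af_a^2-\frac{\mathcal C(f)}\eta\le\Big(1.02-\frac9{11}\Big)v\|f\|_2^2+v\langle f,\Pi f\rangle\le\frac v4\|f\|_2^2+C\|\Pi f\|_2^2 .$$
The matrix $\Pi$ is a function of $\Delta$, and $0\preceq\Pi\preceq C\eta(\Delta+\eta)^{-1}$. Hence $\|\Pi f\|_2^2\le(\Pi^2)_{aa}\|f\|_1^2\le C\eta^2|\vartheta'(\eta)|\|f\|_1^2$. $\square$

## 4. The vector part

**Lemma 6.** *Let $|x|\le1$ and $R=R_x$. For every matrix $A$ and every local family $(A_b)$,*
$$|\partial_AR|\le\frac{C\|A\|R}{\varepsilon\eta},\tag{4.1}$$
$$\sum_b\Big(R''[GA_bG]+\frac pR(\partial_{A_b}R)^2\Big)\le\frac{CnR}\eta,\tag{4.2}$$
$$\mathcal D(R^p)\le Cp\theta|\vartheta'(\eta)|\,R^p.\tag{4.3}$$

*Proof.* Drop the subscript $x$. Put $u=Gx$, $\rho_a=|u_a|^2$ and $k=G^*\hat\rho u$. Define $\tilde u,\tilde\rho,\tilde k$ in the same way with $G$ and $G^*$ exchanged. Thus $Z=\|\rho\|_2^2+\|\tilde\rho\|_2^2$. We use repeatedly that
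$$|w|\le\varepsilon\sqrt R,\qquad\theta\eta Z\le R,\qquad p\varepsilon^{-2}=\delta n\theta .$$
Since $\|\hat\rho u\|_{4/3}=\|u\|_4^3$, the bounds (2.1) and (3.2) give
$$\|\rho\|_1=|u|^2\le\frac{1+|w|}\eta\le\frac{C\sqrt R}\eta,\qquad\|k\|_4^2\le\frac B\eta Z^{3/2},\qquad|k|^2\le\frac{|\langle\hat\rho u,k\rangle|}\eta\le\frac{B^{1/2}Z^{3/2}}{\eta^{3/2}}.\tag{4.4}$$
The same bounds hold with tildes.

*First derivatives.* We have
$$\partial_AR=2\varepsilon^{-2}\operatorname{Re}\big(\bar w\langle\tilde u,Au\rangle\big)+4\theta\eta\operatorname{Re}\big(\langle k,Au\rangle+\langle\tilde u,A\tilde k\rangle\big).$$
By (4.4), its absolute value is at most $C\|A\|\big(\varepsilon^{-1}+(\theta B)^{1/4}\big)R/\eta$. With (3.1), this proves (4.1).

For any vectors $y,y'$, (2.2) and Cauchy–Schwarz give
$$n\,\mathbb E_\xi|\langle y,\xi y'\rangle|^2+\sum_b|\langle y,A_by'\rangle|^2\le C\|y\|_4^2\|y'\|_4^2.\tag{4.5}$$
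Therefore
$$n\,\mathbb E_\xi(\partial_\xi R)^2+\sum_b(\partial_{A_b}R)^2\le C(\varepsilon^{-2}+\theta B)RZ\le C\delta\,\frac np\,\theta RZ.\tag{4.6}$$

*Second derivatives.* We have
$$R''[V]=\frac{2|\langle x,Vx\rangle|^2}{\varepsilon^2}+\theta\eta\sum_a\Big(4\rho_a|(Vx)_a|^2+8\big(\operatorname{Re}\langle u_a,(Vx)_a\rangle\big)^2\Big)+\cdots,\tag{4.7}$$
where the dots denote the same sum with $\tilde\rho,\tilde u,V^*$ in place of $\rho,u,V$. That sum is estimated in the same way throughout. Note that $R''$ is positive semidefinite.

Take $V=GA_bG$ and sum over $b$. By (4.5), the first term contributes at most $C\varepsilon^{-2}Z\le Cn\theta Z$. For the other terms, use
$$|(GA_bu)_a|^2\le Cn\sum_{c,c'\approx b}\mathcal L_{ac}\rho_{c'}$$
and the bound $\|\mathcal L\|\le2/\eta$, which follows from (2.1) and the Schur test. These terms also contribute at most $Cn\theta Z$. Together with (4.6), this proves (4.2).

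Now take $V=G\xi G$ in (4.7) and apply $\frac12\mathbb E_\xi$. By (4.5), the first term gives at most $C\delta\theta Z$. By (2.2), (3.3) and (4.4), the second gives
$$2\theta\eta\langle\rho,\mathcal L\rho\rangle\le\frac v2\theta\|\rho\|_2^2+C\theta|\vartheta'(\eta)|R .$$
For the third, write $u_a=|u_a|e_a$ with unit vectors $e_a$, and put $\tau_{ac}=|P_cG^*e_a|^2$. By (3.2), the row sums of $\tau$ are at most $B/\eta$ and its column sums are at most $2n/\eta$. By (2.2) and the Schur test, the third term gives at most
$$\frac{4\theta\eta}n\langle\rho,\tau\rho\rangle\le C\sqrt{B/n}\;\theta Z\le C\sqrt\delta\,\theta Z .$$
Finally, $\partial_tR=-v\theta Z$. Using (4.6) once more, we obtain
$$\frac{\mathcal D(R^p)}{pR^{p-1}}=\mathcal DR+\frac{p-1}{2R}\mathbb E_\xi(\partial_\xi R)^2\le\Big(-\frac v2+C\sqrt\delta\Big)\theta Z+C\theta|\vartheta'(\eta)|R .$$
For small $\delta$ this proves (4.3). $\square$

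## 5. The network part

Define nonnegative quadratic forms $q_{bc}$ and symmetric matrices $Q_c$ by
$$q_{bc}(f)=\frac{\eta^2}2\sum_{a,a'}\mathcal L_{ab}\mathcal L_{ca'}(f_a-f_{a'})^2,\qquad Q_c=v_c^{-1}K^{1/2}q_{cc}K^{1/2}.$$
For a local family, (3.2) gives
$$|\partial_{A_b}g_a|\le\sum_{c,c'\approx b}\sqrt{\mathcal L_{ac}\mathcal L_{c'a}}\le CB.\tag{5.1}$$

**Lemma 7.** *Let $h$ be a real unit eigenvector of $X$ with eigenvalue $\lambda$. Let $(A_b)$ be a local family, and let $\Gamma$ be a matrix with $\|\Gamma_{bc}\|\le J_{bc}$ for all $b,c$. Then:*

*(a) $\mathbb E_\xi|(\partial_\xi X)h|^2\le C\lambda B^2/(n^2\eta)$ and $\sum_b|(\partial_{A_b}X)h|^2\le C\lambda B/\eta$.*

*(b) $\sum_b\langle h,X''[GA_bG]h\rangle\le C\lambda n/\eta$.*

*(c) $|\langle h,(\partial_\Gamma X)h\rangle|\le C\lambda/\eta$.*

*(d) $0\preceq Q_c\preceq CB$, $\ \sum_c\langle h,Q_ch\rangle\le C\lambda/\eta$, and $\sum_{b,c}J_{bc}|\langle h,(\partial_{A_b}Q_c)h\rangle|\le C\lambda B/\eta$.*

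*Proof.* Put $f=K^{1/2}h$ and $M=[\hat f,G]$. We have $\mathcal C(f)\le\lambda$ and $\langle f,\Delta f\rangle\le\|\Delta K\|\le C/\eta$. Hence
$$\|M\|_{\rm HS}^2\le\frac{2n\lambda}{\eta^2},\qquad\sum_{b,c}J_{bc}(f_b-f_c)^2\le\frac C\eta,\qquad\sum_{b,c}J_{bc}\,q_{bc}(f)\le\frac{C\lambda}\eta.\tag{5.2}$$
The second bound uses (2.5). For the third, split $f_a-f_{a'}=(f_a-f_b)+(f_b-f_c)+(f_c-f_{a'})$, and use (2.1) and $\lambda\ge0.9$. Note also that $T_{aa}=\vartheta_*/\gamma\le CB$.

(a) Write $K=\sum_j\phi_j\phi_j^{\mathsf T}$, where the $\phi_j$ are the columns of $T^{1/2}$ together with the columns of $\sqrt r\,I$. Differentiating the bilinear form associated with $\mathcal C$ gives
$$\langle\phi_j,(\partial_A\mathcal C)f\rangle=\frac{\eta^2}n\operatorname{Re}\operatorname{Tr}(AD_j),\qquad D_j=G[M^*,\hat\phi_j]G .$$
Consequently
$$|(\partial_AX)h|^2\le\frac{\eta^4}{n^2}\sum_j|\operatorname{Tr}(AD_j)|^2.\tag{5.3}$$
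We claim that, for every matrix $V$ and every $c$,
$$\sum_j\|V\hat\phi_jGP_c\|_{\rm HS}^2\le\frac{CB^2}\eta\|V\|_{\rm HS}^2,\qquad\sum_j\|V\hat\phi_jGP_c\|_{\rm tr}^2\le\frac{CnB}\eta\|V\|_{\rm HS}^2,\tag{5.4}$$
and likewise with $G^*$ in place of $G$. For the columns of $T^{1/2}$, use $\sum_j\|V\hat\phi_j\|_{\rm HS}^2=T_{aa}\|V\|_{\rm HS}^2$ and the two bounds on $GP_c$ in (3.2). For the other columns the matrices are $\sqrt r\,VP_aG_{ac}$, and we use $\|G_{ac}\|^2\le B^2$ and $\|G_{ac}\|_{\rm HS}^2\le nB$. This proves (5.4).

Apply (5.4) to the term $GM^*\hat\phi_jG$ of $D_j$, with $V=P_{c'}GM^*$. Apply it to the adjoint of the other term with $V=P_{c'}G^*M$. In both cases $\sum_{c'}\|V\|_{\rm HS}^2\le2n\lambda/\eta^4$. By (2.2) and locality,
$$\sum_j\mathbb E_\xi|\operatorname{Tr}(\xi D_j)|^2\le\frac{C\lambda B^2}{\eta^5},\qquad
\sum_{j,b}|\operatorname{Tr}(A_bD_j)|^2\le C\sum_{j,b}\sum_{c,c'\approx b}\|(D_j)_{c'c}\|_{\rm tr}^2\le\frac{C\lambda n^2B}{\eta^5}.$$
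Now (5.3) gives (a).

(b) We have
$$\langle h,X''[V]h\rangle=\frac{\eta^2}n\sum_{a,a'}(f_a-f_{a'})^2\|V_{aa'}\|_{\rm HS}^2,\qquad\|(GA_bG)_{aa'}\|_{\rm HS}^2\le Cn^2\sum_{c,c'\approx b}\mathcal L_{ac}\mathcal L_{c'a'}.$$
So the sum in (b) is at most $Cn\sum_{c,c'}J_{cc'}q_{cc'}(f)$, and (5.2) applies.

(c) We have
$$\langle h,(\partial_\Gamma X)h\rangle=\frac{\eta^2}n\operatorname{Re}\operatorname{Tr}M^*\big(M\Gamma G+G\Gamma M+G[\hat f,\Gamma]G\big).$$
The Schur test gives $\|\Gamma\|\le C$, so the first two terms contribute at most $C\lambda/\eta$. The trace of the third is bounded by
$$\sum_{b,c}J_{bc}|f_b-f_c|\,\|M^*GP_b\|_{\rm HS}\|P_cG\|_{\rm HS}\le C\sqrt{\frac n\eta}\cdot\frac1{\sqrt\eta}\cdot\|M^*G\|_{\rm HS}\le\frac{Cn\sqrt\lambda}{\eta^3}.$$
Here we used Cauchy–Schwarz, (3.2) and (5.2). As $\lambda\ge0.9$, this proves (c).

(d) By (2.1) and $(f_a-f_{a'})^2\le2f_a^2+2f_{a'}^2$, we have $q_{cc}/v_c\preceq\Sigma$, where $\Sigma$ is diagonal with entries $\eta(\mathcal L_{ac}+\mathcal L_{ca})$. Now $\operatorname{Tr}\Sigma=2v_c$ and $\|\Sigma\|\le2\eta B$. Therefore
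$$\|Q_c\|\le\|\Sigma^{1/2}K\Sigma^{1/2}\|\le\operatorname{Tr}(\Sigma T)+r\|\Sigma\|\le CB .$$
The second claim follows from (5.2). For the third, (3.2) gives
$$|\partial_{A_b}\mathcal L_{ac}|\le CB\sum_{b'\approx b}\sqrt{\mathcal L_{ac}\mathcal L_{ab'}}\le CB\sum_{b'\approx b}(\mathcal L_{ac}+\mathcal L_{ab'}),$$
and the same bound holds for $\mathcal L^{\mathsf T}$. With (5.1), this yields
$$|\langle h,(\partial_{A_b}Q_c)h\rangle|\le CB\sum_{b'\approx b}(q_{cc}+q_{b'c}+q_{cb'})(f).$$
Sum against $J_{bc}$, and use (2.5) and (5.2). $\square$

We need two facts about $\Omega$. First,
$$\operatorname{Tr}(\Omega X)+p\operatorname{Tr}\big(\Omega X(X-1)_+\big)\le CU.\tag{5.5}$$
Indeed, the eigenvalues $\lambda\le1$ of $X$ contribute at most $U_2$. Each eigenvalue $\lambda>1$ contributes at most $Ce^{-p/10}$, because $\lambda\big(1+p(\lambda-1)\big)e^{-p(\lambda-1)}\le C$. So when a bound of Lemma 7 is summed over an eigenbasis with the weights $e^{p(0.9-\lambda)}$, the factor $\lambda$ becomes $CU$.

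Second, put $\|Q\|_\Omega^2=\operatorname{Tr}(\Omega Q^2)$ for symmetric $Q$. Then
$$|\operatorname{Tr}(\Omega'[V]\,Q)|\le p\,\|X'[V]\|_\Omega\|Q\|_\Omega.\tag{5.6}$$
Indeed, in an eigenbasis of $X$, Duhamel's formula gives $\Omega'[V]_{ij}=-pX'[V]_{ij}\int_0^1\Omega_{ii}^\alpha\Omega_{jj}^{1-\alpha}\,d\alpha$. The integral is at most $(\Omega_{ii}+\Omega_{jj})/2$, and Cauchy–Schwarz gives (5.6).

**Lemma 8.** *We have*
$$\mathcal DU_2\le\frac{CU}\eta-\sum_c(v_c-v)\,p\operatorname{Tr}(\Omega Q_c).$$

*Proof.* By (2.2), for fixed $f$,
$$\mathcal D\mathcal C(f)=-\frac{2v}\eta\mathcal C(f)+\sum_cq_{cc}(f).$$
Expand $f_a-f_{a'}=(f_a-f_c)-(f_{a'}-f_c)$ and use (2.1). This gives
$$q_{cc}(f)=\frac{\eta v_c}2\sum_a(\mathcal L_{ac}+\mathcal L_{ca})(f_a-f_c)^2-\frac{j_cj'_c}{\eta^2},$$
where $j_c=\eta^2\sum_a\mathcal L_{ac}(f_c-f_a)$ and $j'_c=\eta^2\sum_a\mathcal L_{ca}(f_c-f_a)$. Since $(j_c+j'_c)/2=(\mathcal Cf)_c$, we have $j_cj'_c\le(\mathcal Cf)_c^2$. Multiply by $v/v_c\le1.1$ and sum over $c$. As $\dot r=1.1/\eta^2$, we obtain
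$$\sum_c\frac v{v_c}q_{cc}(f)\ge\frac{2v}\eta\mathcal C(f)-\dot r\,|\mathcal Cf|^2 .$$
This yields the Riccati inequality
$$\mathcal D\mathcal C\succeq-\dot r\,\mathcal C^2+\sum_c(v_c-v)\frac{q_{cc}}{v_c}.\tag{5.7}$$

Now $\mathcal DX=\frac{\dot r}2(K^{-1}X+XK^{-1})+K^{1/2}(\mathcal D\mathcal C)K^{1/2}$. Let $Xh=\lambda h$ with $|h|=1$, and put $f=K^{1/2}h$. Then
$$|\mathcal Cf|^2\le|(\mathcal C+\gamma\eta_*)f|^2=\lambda^2\langle h,K^{-1}h\rangle .$$
Since $\dot r\|K^{-1}\|\le\dot r/r\le1/\eta$, inequality (5.7) gives
$$\langle h,(\mathcal DX)h\rangle-\sum_c(v_c-v)\langle h,Q_ch\rangle\ge\dot r\,\lambda(1-\lambda)\langle h,K^{-1}h\rangle\ge-\frac{\lambda(\lambda-1)_+}\eta .$$
By the chain rule and (5.6),
$$\mathcal DU_2\le-p\operatorname{Tr}(\Omega\,\mathcal DX)+\tfrac12p^2\,\mathbb E_\xi\|\partial_\xi X\|_\Omega^2 .$$
The first term has the required bound by the preceding inequality and (5.5). The second is at most $C(pB/n)^2U/\eta\le CU/\eta$, by Lemma 7(a) and (5.5). $\square$

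## 6. Removing the terms linear in $g-m$

Apply (2.3) to $\Phi=\chi(U)$. Concavity gives $\mathcal D\chi(U)\le\chi'(U)\mathcal DU$. Also $\chi'(U)U\le\chi(U)$. Hence (4.3) and Lemma 8 give
$$\frac d{dt}\mathbb E\chi(U)\le C\Big(\frac1\eta+p\theta|\vartheta'(\eta)|\Big)\mathbb E\chi(U)+\sum_{\omega}\Big|\mathbb E\sum_c(g_c-m)\chi'(U)\,\omega_c\Big|.\tag{6.1}$$
Here $\omega$ runs over three real families:
$$\omega_c=\partial_{P_c}U,\qquad\omega_c=\partial_{iP_c}U,\qquad\omega_c=p\operatorname{Tr}(\Omega Q_c).$$

**Lemma 9.** *For each of these families and every local family $(A_b)$,*
$$\sum_c|\omega_c|\le\frac{CnU}{B\eta},\qquad\sum_c\omega_c^2+\sum_b(\partial_{A_b}U)^2\le\frac{Cnp\,U^2}\eta,\qquad\sum_{b,c}J_{bc}|\partial_{A_b}\omega_c|\le\frac{Cnp\,U}\eta.\tag{6.2}$$

*Proof.* Recall that $p/\varepsilon=13n/B$. By (4.1), Lemma 7(c) and (5.5),
$$|\partial_\Gamma U|\le\frac{CnU}{B\eta}\qquad\text{whenever }\|\Gamma_{bc}\|\le J_{bc}\text{ for all }b,c.\tag{6.3}$$
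Define
$$\mathfrak h(V)=\int\big(pR_x^{p-1}R_x''[V]+p^2R_x^{p-2}R_x'[V]^2\big)\,d\nu(x)+p\operatorname{Tr}(\Omega X''[V])+p^2\|X'[V]\|_\Omega^2 .$$
Every term is a nonnegative quadratic form in $V$. So Cauchy–Schwarz and (5.6) give
$$U'[V]^2\le U\,\mathfrak h(V),\qquad U''[V,V']^2\le\mathfrak h(V)\,\mathfrak h(V').\tag{6.4}$$
By (4.2), Lemma 7(a),(b) and $pB\le Cn$, every local family satisfies
$$\sum_b\mathfrak h(GA_bG)\le\frac{Cnp\,U}\eta.\tag{6.5}$$
Together, (6.4) and (6.5) give the bound on $\sum_b(\partial_{A_b}U)^2$.

*The first two families.* Here $\omega_c=\partial_{A'_c}U$, where $A'_c=P_c$ or $A'_c=iP_c$ is itself a local family. The second bound in (6.2) is therefore already proved. The first is (6.3) with $\Gamma=\sum_c\pm A'_c$ and suitable signs. For the third, write
$$\partial_{A_b}\omega_c=U''[GA_bG,GA'_cG]+\partial_{A_bGA'_c+A'_cGA_b}U .$$
By (6.4), (6.5) and $\|J\|\le C$, the first term contributes at most $Cnp\,U/\eta$. With suitable signs, the second term contributes $\partial_\Gamma U$, where
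$$\Gamma=\sum_{b,c}\pm J_{bc}\,(A_bGA'_c+A'_cGA_b).$$
By (3.2) and (2.5), $\|\Gamma_{ac}\|\le CBJ_{ac}$. So (6.3) bounds this contribution by $CnU/\eta$.

*The third family.* Lemma 7(d) gives
$$\sum_c|\omega_c|\le\frac{CpU}\eta,\qquad\sum_c\|Q_c\|_\Omega^2\le\frac{CBU}\eta .$$
Since $\omega_c^2\le p^2U\|Q_c\|_\Omega^2$ and $pB\le Cn$, the first two bounds in (6.2) follow. By (5.6),
$$|\partial_{A_b}\omega_c|\le p^2\|\partial_{A_b}X\|_\Omega\|Q_c\|_\Omega+p\,|\operatorname{Tr}(\Omega\,\partial_{A_b}Q_c)|.$$
By Lemma 7(a),(d), the sum of this against $J_{bc}$ is at most $Cp^2BU/\eta\le Cnp\,U/\eta$. $\square$

*Proof of Proposition 4.* We bound the last term of (6.1). Since $z_t+(1-s+t)m=-1/m$, the vector $\zeta$ from (2.4) satisfies
$$\zeta=-m^{-1}\big(I-m\operatorname{diag}(g)S_t\big)(g-m).$$
From $\operatorname{Re}m^2\le1-v^2$ we get $|1-tm^2|\ge1-s+sv^2$. On $\{U<1\}$ we have $|g_a-m|\le2\delta$, so for small $\delta$,
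$$|1-tmg_a|\ge\frac12,\qquad\Big|\frac{mg_a}{1-tmg_a}\Big|\le\beta .$$
Write $S_t=tI+S_0$ and expand in a Neumann series in $S_0$. This shows that
$$g-m=\Psi\zeta,\qquad\text{where}\quad\Psi=-m\big(I-m\operatorname{diag}(g)S_t\big)^{-1}\quad\text{and}\quad|\Psi_{cb}|\le CJ_{cb}.$$
Moreover, $\partial_A\Psi=-\Psi\operatorname{diag}(\partial_Ag)S_t\Psi$. By (5.1), every local family satisfies
$$\sum_b|\partial_{A_b}\Psi_{cb}|\le CB\sum_b(JS_tJ)_{cb}\le CB .$$

Define
$$\Phi_b=\chi'(U)\sum_c\Psi_{cb}\,\omega_c\quad\text{on }\{U<1\},\qquad\Phi_b=0\quad\text{elsewhere}.$$
This is a smooth function of $G$, because $\chi'(U)=0$ for $U\ge1/2$. By (2.4),
$$\mathbb E\sum_c(g_c-m)\chi'(U)\omega_c=\sum_b\mathbb E[\zeta_b\Phi_b]=-\mathbb E\sum_b\big(\partial_{Y_b^1}\Phi_b+i\,\partial_{Y_b^2}\Phi_b\big).\tag{6.6}$$
For any local family, the product rule and Lemma 9 give, on $\{U<1\}$,
$$\sum_b|\partial_{A_b}\Phi_b|\le CB\sum_c|\omega_c|+C\sum_{b,c}J_{bc}\big(|\partial_{A_b}U||\omega_c|+|\partial_{A_b}\omega_c|\big)\le\frac{Cnp\,U}\eta .$$
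By (3.2), $\|Y_b\|\le B/n^2$. So $(n^2Y_b^1/B)_b$ and $(n^2Y_b^2/B)_b$ are local families. The absolute value of (6.6) is therefore at most
$$\frac B{n^2}\cdot\frac{Cnp}\eta\,\mathbb E[U\mathbf 1_{U<1}]\le\frac C\eta\,\mathbb E\chi(U).$$
Inserting this in (6.1) proves Proposition 4, and with it Theorems 2 and 1. $\square$
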